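\documentclass[oneside,10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\usepackage[shortlabels]{enumitem}

\def\EE{\mathcal{E}}
\def\FF{\mathcal{F}}
\def\DD{\mathcal{D}}
\def\PP{\mathbb{P}}
\def\QQ{\mathbb{Q}}
\def\E{\mathbb{E}}
\def\BBB{\mathsf{B}}
\def\CCC{\mathsf{C}}
\def\Cl{\mathrm{Cl}}
\def\Arm{\mathrm{Arm}}
\def\LLL{\mathrm{L}}
\def\eps{\varepsilon}
\def\one{\mathbf{1}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Rigidity of the noise of percolation]{Rigidity of the noise of percolation:\\ its self-joinings and its largest extension}
\author{Claude}
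\date{Autonomous unpublished manuscript}

\begin{abstract}
The scaling limit of critical planar percolation is a black noise. We determine all of its self-joinings, that is, all translation-invariant couplings of two copies that are independent over disjoint regions. Up to an exchange of the two colours, each of them arises by running dynamical percolation for some time $t\in[0,\infty]$. Consequently the noise has no non-trivial proper subnoise, and the exchange of colours is its only non-trivial automorphism. A non-conformal linear image of percolation can be joined to percolation only independently. We also solve, for this noise, Tsirelson's problem of extending a noise to a greatest class of domains. Every $\sigma$-field of the noise-type completion is the $\sigma$-field of a Borel set, and the completion contains every noise-type Boolean algebra that contains the $\sigma$-fields of squares.
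\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and aims}
When Tsirelson conjectured that the scaling limit of critical planar percolation is a noise, he added: ``It would be the most important example of a black noise!'' \cite[Section~8]{Ts04b}. Schramm and Smirnov \cite{SS} proved the conjecture. Their theorem says that the limit can be cut along straight lines into independent pieces and then reassembled. It leaves open two basic questions about the resulting object.

(a) In which other ways can it be cut? Tsirelson attached to every noise a canonical Boolean algebra of $\sigma$-fields, its completion. With percolation as the leading example, he observed that ``it remains unclear how to relate the $\sigma$-fields belonging to the completion to something like planar domains'' \cite[Section~1.6]{Ts14}.

(b) In which ways can it be perturbed locally? This includes the determination of its subnoises, of its automorphisms, and of the noises isomorphic to it.

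Vidmar and Warren \cite{VW} answered (a) for the one-dimensional noise of splitting, and described the answer through self-couplings of a Brownian motion. They find the domain of a $\sigma$-field from its classical part, and they point out that black noises, which have no classical part, call for other ideas. Their noise also shows why (b) is delicate. It consists of a Wiener noise and of random signs at the local maxima, and the signs can be forgotten, flipped or resampled on their own. Nothing in the construction of the percolation limit excludes hidden layers of this kind.

We answer (a) for percolation, and we answer (b) for all perturbations that are homogeneous in space and preserve the law.

\subsection{The setting in outline}

\subsubsection{Noises and completions}
A noise over the plane assigns a $\sigma$-field $\FF_A$ to each elementary set $A$, in a translation-covariant way. Disjoint sets receive independent $\sigma$-fields, and unions correspond to joins. The range $\BBB$ of this map is a \emph{noise Boolean algebra}: a distributive lattice of $\sigma$-fields, containing the trivial and the full one, in which each member $y$ has a complement $y'$ that is independent of $y$. Let $\Cl(\BBB)$ be the closure of $\BBB$ under monotone sequential limits. Its members that have a complement in $\Cl(\BBB)$ form the \emph{completion} $\overline\BBB$, which is again a noise Boolean algebra \cite[Theorems~1.6 and~1.7]{Ts14}.

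\subsubsection{Joinings}
A \emph{joining} of two noises is a translation-invariant coupling under which the pair is independent over disjoint regions; compare \cite[Section~4]{Ts04a}. An isomorphism gives a joining. So does a subnoise, if one keeps it and resamples the rest. The self-joinings of scalar white noise are labelled by a correlation coefficient in $[-1,1]$. For a black noise, the resampling procedure which produces the coefficients in $[0,1)$ gives only the independent joining.

\subsubsection{Percolation and its dynamics}
Let $\omega$ be the scaling limit of critical site percolation on the triangular lattice, and let $\bar\omega$ be $\omega$ with black and white exchanged. Resampling the sites at a suitable rate, which vanishes with the mesh, gives in the limit a stationary Markov process $(\omega_t)_{t\ge0}$. This is the dynamical percolation of Garban, Pete and Schramm \cite{GPS13,GPS18}. Let $\omega_\infty$ be an independent copy of $\omega_0$. The pairs $(\omega_0,\omega_t)$ and $(\omega_0,\bar\omega_t)$ are joinings for all $t\in[0,\infty]$.

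\subsection{Main results and discussion}
\begin{enumerate}[(I)]
\item\label{I} \emph{Every self-joining of the noise of percolation has the law of $(\omega_0,\omega_t)$ or of $(\omega_0,\bar\omega_t)$ for some $t\in[0,\infty]$.}
\item\label{II} \emph{If an invertible linear map $M$ is not a similarity, then the only joining of $\omega$ with $M\omega$ is the independent one.}
\item\label{III} \emph{For a Borel set $E$ let $\FF_E$ be the intersection of the $\sigma$-fields of its open neighbourhoods. The map $E\mapsto\FF_E$ is a homomorphism from an algebra $\overline\EE$ of Borel sets onto $\overline\BBB$. Every noise Boolean algebra that contains $\BBB$ is contained in $\overline\BBB$.}
\end{enumerate}
These are Theorems~\ref{thm:joinings} and~\ref{thm:extension}.

By \ref{I}, the self-joinings of percolation are labelled by $\pm e^{-t}\in[-1,1]$, just as for white noise. No regularity, reversibility or smallness is assumed of the joining. Several consequences are drawn in Corollary~\ref{cor:main}. The noise has no subnoise other than the trivial one and itself, so it has no hidden layer and is not a product of two non-trivial noises. Its automorphism group has two elements. On the lattice, every stationary finite-range rule that preserves the critical measure acts on large crossings, along subsequences and up to the colour exchange, as independent resampling does.

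By \ref{II}, the noise determines the conformal structure of the plane. The linear images of percolation thus give a continuum of pairwise non-isomorphic black noises.

In \ref{III}, the algebra $\overline\EE$ consists of the sets that split almost every spectral set into two compact parts. This criterion, and the spectral description of $\FF_E$, are those of \cite[Section~3]{VW}. What is new is that for percolation they account for the whole completion. The last assertion of \ref{III} goes beyond question (a), since by its definition $\overline\BBB$ is largest only \emph{within} $\Cl(\BBB)$.

Earlier work treats particular perturbations. For percolation these include independent resampling \cite{BKS,GPS10,GPS18,TV}, resampling at inhomogeneous rates \cite{GHSS}, and exclusion dynamics \cite{BGS}. The Brownian web and the directed landscape are also planar black noises \cite{EF,HP,GGH}, and dynamics have been constructed on them \cite{HW,Bh}. We know of no earlier determination of all the self-joinings of a black noise. The statements \ref{I} and \ref{II} are analogues of minimal self-joinings \cite{Ru} and of disjointness \cite{Fu} in ergodic theory. We make no claim about other lattices or about joinings of more than two copies.

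The proof of \ref{I} looks at a joining $(\omega,\omega')$ on small scales. Suppose that black paths of $\omega'$ can cross paths of $\omega$ of either colour. Then a circuit of $\omega'$ can be threaded through the four arms of a pivotal point of $\omega$. The two configurations therefore have essentially no pivotal points in common, and we deduce that they are independent. Otherwise $\omega'$ is close to $\omega$ or to $\bar\omega$ on small scales. A second moment argument then shows that local discrepancies occur at a finite rate. Seen from far away, each discrepancy is a switch between the two ways of connecting four arms, and Lindeberg's replacement method shows that the rate determines the joining.

For \ref{III}, we assign a small square to a $\sigma$-field $x$ or to $x'$ according to which of the two has more influence nearby, and we show that the error vanishes in the limit.

Our tools come from several sources. The separation of arms is due to Kesten \cite{Ke}. The mixing of the four-arm measure (Lemma~\ref{lem:mixing}) is a weak form of the coupling property of \cite[Section~3]{GPS13}. Four-arm events shared by two coupled configurations are central in \cite{GPS10,TV}. Lemma~\ref{lem:flow} is modelled on Lyons' analysis of percolation on trees \cite{Ly}.

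\subsection{Article structure}
Section~\ref{sec:prelim} collects the facts we use about percolation. Section~\ref{sec:local} estimates the influence of an arbitrary local change. Sections~\ref{sec:joinings} and~\ref{sec:extension}, which are independent of each other, treat the joinings and the extension. Three lemmas on arms are proved in Appendix~\ref{app}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and conventions}
Distances are taken in the supremum norm. We write $\DD_n$ for the half-open dyadic squares of side $2^{-n}$, $\EE$ for the algebra generated by all dyadic squares, and $\Lambda:=[0,1)^2$. A square $D$ has side $r_D$, and $aD$ is the closed concentric square of side $ar_D$. Distances from a square are measured from its centre. Two dyadic squares of the same side $r$ are \emph{apart} if their distance is at least $30r$. The letters $c,C$ denote positive constants that may change from line to line. All $\sigma$-fields are complete.

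\subsection{The noise of percolation and its dynamics}
Colour the faces of a hexagonal lattice of mesh $\eta$ black or white by fair independent coins. A \emph{quad} $Q$ is a Jordan polygon with two disjoint marked boundary arcs, and $f_Q$ is the indicator that a black path in $Q$ joins them. Let $\mathcal Q$ be the countable family of quads with axis-parallel sides whose vertices and arc endpoints are dyadic. For a square $R$, let $\chi_R$ be the indicator of a black left--right crossing of $100R$.

As $\eta\to0$ the variables $f_Q$ converge jointly in law, and the limit is $\omega$; see \cite{SS,CN} and \cite[Section~2.3]{GPS13}. Its law is invariant under similarities and under $\omega\mapsto\bar\omega$. The probability of crossing a quad is a strictly monotone function of its conformal modulus \cite{Sm}. For open $U$ let $\FF_U$ be generated by the $f_Q$ with $Q\subset U$. For $A\in\EE$ let $\FF_A$ be the $\sigma$-field of the interior of $A$. We use three published results.
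\begin{enumerate}[(S1)]
\item\label{S1} The map $Q\mapsto f_Q(\omega)$ is continuous in probability for uniform convergence of quads \cite[Lemma~5.1]{SS}. In particular, quads from $\mathcal Q$ suffice to generate $\FF_U$.
\item\label{S2} If $\Gamma$ is a finite union of segments, then $\FF_{U\setminus\Gamma}=\FF_U$ \cite[Theorem~1.19]{SS}. In particular, $\BBB:=\{\FF_A:A\in\EE\}$ is a noise Boolean algebra.
\item\label{S3} Resample each hexagon at rate $\eta^2/\alpha_\eta$, where $\alpha_\eta$ is the probability of four alternating arms from a hexagon to distance $1$. The finite-dimensional laws converge to those of a reversible Markov process $(\omega_t)$, and $(\omega_0,\omega_t)$ converges in law to an independent pair as $t\to\infty$. See \cite{GPS18} and \cite[Theorems~1.3 and~1.4(i), with $\gamma=0$]{GHSS}.
\end{enumerate}

A \emph{cylinder function} $F$ is a function of finitely many $f_Q$, $Q\in\mathcal Q$, and $\Gamma_F$ is the union of the boundaries of these quads. We mostly use \ref{S2} in the following form.
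\begin{equation}\label{eq:avoid}
\parbox{0.86\textwidth}{Given $\Gamma$, any element of $\LLL^2$ can be approximated by a cylinder function whose quads lie in the interior of a bounded $A\in\EE$ at positive distance from $\Gamma$.}
\end{equation}

\subsection{Some properties of lattice percolation}\label{sub:lattice}
In statements about the lattice, all regions are fixed first and the mesh is then taken small. Regions are replaced by their approximations by hexagons in the usual way.

\subsubsection{Arms}
For concentric squares $R\subset R'$, let $\Arm(R,R')$ be the event that four arms of alternating colours cross the annulus $R'\setminus R$. By \cite{SW}, \cite[Theorem~1.2]{DGLZ} and quasi-multiplicativity \cite{Ke,No},
\begin{equation}\label{eq:arm}
\PP(\Arm(R,R'))\asymp(r_R/r_{R'})^{5/4}.
\end{equation}
Six alternating arms have probability at most $C(r_R/r_{R'})^2$, and so do three disjoint arms of any colours in a half-plane \cite[Theorem~24]{No}. The usual count of pivotal hexagons gives the following bound for $Q\in\mathcal Q$, also when only some of the hexagons are updated:
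\begin{equation}\label{eq:firstmoment}
\PP(f_{z+\rho Q}\text{ changes during the time interval }[0,t])\le C_Q\,t\rho^{3/4}.
\end{equation}

\subsubsection{Boundary connections}
For a square $R$ let $\pi_R$ be the set of pairs of points of $\partial R$ that are joined by a black path in $R$. Consider two colourings that differ only in a smaller square inside $R$. If they have the same $\pi_R$, then they have the same $\pi_{R'}$ for all $R'\supset R$, and the same $f_Q$ whenever $\partial Q\cap R=\emptyset$. If they do not, then by duality $R$ contains two paths with alternating endpoints on $\partial R$, one black in one colouring and the other white in the other. These paths cross, so both visit the smaller square. In particular, four alternating arms join that square to $\partial R$.

Call an annulus $R'\setminus R$ \emph{simple} if exactly four interfaces cross it. It is then crossed by exactly two black and two white clusters. Its \emph{bit} is the indicator that the two black clusters are connected in $R'$. The colours in the annulus and the bit together determine $\pi_{R'}$. By the arm estimates,
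\begin{equation}\label{eq:simple}
\PP\big(KR\setminus R\text{ is not simple}\mid\Arm(R_0,R_3)\big)\le CK^{-3/4}\quad\text{if }R_0\subset R\subset KR\subset R_3.
\end{equation}

\subsubsection{Ports and gluing}
Let $V$ be a closed polygonal region, called a core. A \emph{port} of $V$ is a polygon $U$ together with a square $q$ such that $3q\subset U\setminus V$. A monochromatic path through $V$ \emph{lands} at one or two given ports if it ends in their squares $q$ and stays in the union of $V$ and their polygons $U$. By Kesten's separation theorem \cite{Ke}, \cite[Theorem~11]{No}, the lower bound in \eqref{eq:arm} persists if the four arms must land at prescribed ports on the two sides of the annulus, of sizes proportional to $r_R$ and $r_{R'}$.

Suppose that several cores are given, with ports at positive distance from each other and from the other cores. Consider the event that paths of prescribed colours land at prescribed ports. Draw disjoint corridors outside the cores. Each starts at a port and avoids the other ports, except that it may end at a port of the same colour. By the Russo--Seymour--Welsh (RSW) bounds, with probability bounded below each annulus $3q\setminus q$ contains a circuit, and each corridor a lengthwise crossing, of the relevant colour.

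Given the colours in the cores, all these events are monotone in the same direction on each connected piece of the union of ports and corridors. So, by Harris' inequality, the paths can be prolonged along the corridors at the cost of a factor that depends only on the shape of the picture; compare \cite[Lemma~13]{No}. We call this \emph{gluing}. It remains valid in the presence of any event determined in the cores. It also remains valid if different pieces use different percolation configurations, provided the pieces are independent of each other and of the cores.

\subsubsection{Three lemmas}
The following are variants of known results. Proofs are in Appendix~\ref{app}.

\begin{lemma}\label{lem:landing}
For each $\eps>0$ there is a finite list of systems of four ports of $5R$, lying in $6R$ and the same for all squares $R$ up to translation and scaling, with the following property. On an event of probability at least $1-\eps$, determined outside $4R$, any four alternating arms across $5R\setminus4R$ can be replaced by paths outside $4R$ that have the same colours and inner endpoints and land, in the same cyclic order, at the ports of one system.
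\end{lemma}

In the next two lemmas the squares are concentric and $\QQ:=\PP(\,\cdot\mid\Arm(R_0,R_3))$.

\begin{lemma}\label{lem:extend}
Let $R_0\subset R\subset100R\subset R_3$, and let $N$ be an event with $\QQ(N)\ge\eps$ that is determined in $R$, possibly with the help of additional randomness attached to $R$. Then, with probability at least $c_\eps(r_{R_0}/r_R)^{5/4}$, the event $N$ occurs and four alternating arms from $R_0$ land at a certain system of ports of $5R$. The system comes from a finite list that depends only on $\eps$.
\end{lemma}

\begin{lemma}\label{lem:mixing}
For each $\eps>0$ the following holds for all large $K$. Let $R_0\subset R_1\subset KR_1\subset R_2\subset R_3$. If $\phi$ is determined in $R_1$, $\psi$ is determined outside $R_2$, and both are bounded by $1$, then $|\QQ[\phi\psi]-\QQ[\phi]\QQ[\psi]|\le\eps$.
\end{lemma}

\section{Local couplings and their influence}\label{sec:local}

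\begin{definition}
A \emph{local coupling} is a finite family $(\omega^j)_j$ of copies of $\omega$, or of linear images of $\omega$, such that the $\sigma$-fields $\bigvee_j\FF_{U_i}(\omega^j)$ are independent whenever the open sets $U_i$ are pairwise disjoint. A \emph{joining} is a local coupling with two components whose joint law is invariant under translations.
\end{definition}

Take a finite partition of the plane into sets from $\EE$. By \ref{S2}, $\omega$ is a measurable function of its independent restrictions to the parts. We may apply this function to restrictions taken from different copies of $\omega$ in a local coupling. The result is again a copy of $\omega$, which we call a \emph{hybrid}. For a pair $(\omega,\omega')$ we write $\omega^A$ for the hybrid that equals $\omega'$ on $A$ and $\omega$ elsewhere.

\begin{lemma}\label{lem:versions}
Every local coupling has a sequence of \emph{lattice versions}. These are families of lattice percolations with meshes $\eta_k\to0$, whose restrictions to the squares of $\DD_k$ are independent, and for which the crossing indicators of all components and hybrids converge jointly in law to those of the local coupling.
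\end{lemma}
\begin{proof}
Fix $k$. Couple $\omega$ with lattice percolations of mesh $\eta\to0$ so that each $f_Q$ converges in probability. For $D\in\DD_k$, consider the conditional law, given $\FF_D$, of the colours of the hexagons centred in $D$. Given the local coupling, sample from this kernel independently for each $D$ and each component. For a linear image use the image lattice. We obtain lattice percolations with the required independence, and $f_Q$ converges in probability whenever $Q$ lies in the interior of a square of $\DD_k$.

By \ref{S2}, any $f_Q$ is close in probability to a function of finitely many such indicators. By convergence in law, the same is true for every lattice percolation of small mesh. So $f_Q$ converges in probability for each component, and for each hybrid formed from squares of $\DD_k$. Now let $k\to\infty$ and diagonalize.
\end{proof}

The second paragraph also shows that lattice dynamical percolation provides lattice versions of $(\omega_0,\omega_t)$. When we work with lattice versions, $k$ tends to infinity before any other limit is taken, and we omit error terms that vanish in this limit. Events determined in regions at positive distance from each other are then independent, so gluing applies.

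Fix a local coupling $(\omega,\omega')$ of two copies of percolation. For a cylinder function $F$ and $A\in\EE$ put
\[
I_F(A):=\PP(F(\omega)\ne F(\omega^A)).
\]
Say that $A$ \emph{matters} in a hybrid $\hat\omega$ that equals $\omega$ on $A$ if substituting $\omega'$ on $A$ changes $F(\hat\omega)$. By locality this has probability $I_F(A)$ for every such $\hat\omega$. Hence $I_F$ is subadditive over disjoint unions. It need not be monotone.

Let $D$ be a dyadic square of side $r$. Let $Q_D$ be the union of $8D$ and the concentric rectangle of width $16r$ and height $2r$, with the two short sides of that rectangle marked. There is a \emph{cross} at $D$ if one of $\omega,\omega^D$ has a black crossing of $Q_D$ and the other has a white crossing of $Q_D$ turned by a right angle. On the lattice, the paths of a cross land at four ports of $8D$ lying in $22D$. Put
\[
S(D):=\PP(\text{cross at }D),\qquad\sigma(D):=r_D^{5/4}S(D),\qquad\sigma^*(D):=\sup_{D'\subset D}\sigma(D'),
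\]
where $D'$ ranges over dyadic squares. Clearly $\sigma^*(D)\le r_D^{5/4}$. If $\omega$ and $\omega'$ are independent, then $S(D)\ge c$, by RSW in two thin strips that meet only inside $D$. On the lattice, let $Z_D$ be the event that $\pi_{3D}(\omega)\ne\pi_{3D}(\omega^D)$.

The next proposition says that, however complicated the local change, crosses control its effect. The constants do not depend on the coupling.

\begin{proposition}\label{prop:influence}
Let $D,D_1,D_2$ be dyadic squares of side $r$.
\begin{enumerate}[(i)]
\item\label{inf:Z} On the lattice, $\PP(Z_D)\le Cr^{-5/4}\sigma^*(D)$.
\item\label{inf:U1} If $D$ is at distance at least $\delta\ge10r$ from $\Gamma_F$, then $I_F(D)\le C\delta^{-5/4}\sigma^*(D)$.
\item\label{inf:U2} Let $D_1,D_2$ be at distance $d\in[30r,\delta/10]$ from each other and at least $\delta$ from $\Gamma_F$. The probability that $D_1$ matters in one given hybrid and $D_2$ matters in another is at most $C(d\delta)^{-5/4}\sigma^*(D_1)\sigma^*(D_2)$.
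\item\label{inf:L1} If $D$ lies in a dyadic square $R$, then $I_{\chi_R}(D)\ge c\,r_R^{-5/4}\sigma(D)$.
\item\label{inf:L2} Let $D_1,D_2\subset\Lambda$ be at distance $d\in[30r,Lr]$, and let $D_i'\subset D_i$ be dyadic. With $\chi:=\chi_\Lambda$,
\[
\PP\Big(\chi(\omega)-\chi(\omega^{D_1'})-\chi(\omega^{D_2'})+\chi(\omega^{D_1'\cup D_2'})\ne0\Big)\ge c_L\,r^{-5/4}\sigma(D_1')\sigma(D_2').
\]
\end{enumerate}
In \ref{inf:U2} the hybrids may involve further components, and different components may be substituted on $D_1$ and $D_2$, each with its own $\sigma^*$.
\end{proposition}
\begin{proof}
\ref{inf:Z}. The four children $D'$ of $D$ satisfy $5D'\subset3D$. Substituting $\omega'$ on them one at a time gives
\[
\PP(Z_D)\le\sum_{D'}\PP\big(\pi_{5D'}(\omega)\ne\pi_{5D'}(\omega^{D'})\big).
\]
The event in the term of $D'$ is contained in $Z_{D'}$. Apply Lemma~\ref{lem:landing} to $D'$ with $\eps=1/20$. Its exceptional event is independent of $Z_{D'}$, so it contributes at most $\PP(Z_{D'})/20$. Off the exceptional event, take a black and a white path in $5D'$ with alternating endpoints, and reroute their four ends so that they land at one of finitely many systems of ports. Gluing turns each such event into a cross at $D'$. Hence
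\[
\PP(Z_D)\le\sum_{D'}\Big(CS(D')+\tfrac1{20}\PP(Z_{D'})\Big).
\]
Iterate $j$ times and let $j\to\infty$. The remainder is at most $5^{-j}$. A descendant $D'$ of generation $i$ has $S(D')\le2^{5i/4}r^{-5/4}\sigma^*(D)$, and the resulting series converges because $2^{5/4}<5$.

\ref{inf:U1}. On the lattice, a change of $F$ requires $Z_D$ and, independently, four alternating arms from $4D$ to distance $\delta/2$. Use \ref{inf:Z} and \eqref{eq:arm}.

\ref{inf:U2}. Five independent events must occur. For $i=1,2$, the substitution on $D_i$ changes $\pi_{3D_i}$ in the $i$-th hybrid, and that hybrid has four arms from $4D_i$ to distance $d/3$. Also, the first hybrid has four arms around $D_1$ from distance $2d$ to distance $\delta/2$. Multiply the probabilities.

\ref{inf:L1}. Glue a cross at $D$ to four arms that lead to the four sides of $100R$, with the black ones going left and right. This costs a factor $c(r/r_R)^{5/4}$.

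\ref{inf:L2}. In the same way, prolong the paths of a cross at $D_i'$ to fixed ports of $24D_i$ lying in $28D_i$. The resulting event has probability at least $cr^{-5/4}\sigma(D_i')$, and the two events are independent. Glue the two black paths in series. Join the ends of the two white paths on each side of the combined black path. Finally glue the four free ends to arms that lead to the sides of $100\Lambda$. There are boundedly many relative positions of $D_1$ and $D_2$, so all this costs a factor $c_Lr^{5/4}$. On the resulting event, exactly one of the four configurations has a black left--right crossing.
\end{proof}

\section{The joinings}\label{sec:joinings}

\begin{theorem}\label{thm:joinings}
\leavevmode
\begin{enumerate}[(i)]
\item\label{join:i} Let $(\omega,\omega')$ be a joining of two copies of percolation. There is $t\in[0,\infty]$ such that $(\omega,\omega')$ has the law of $(\omega_0,\omega_t)$ or of $(\omega_0,\bar\omega_t)$.
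\item\label{join:ii} Let $(\omega,\omega')$ be a joining in which $\omega'$ has the law of $M\omega$, where the invertible linear map $M$ is not a similarity. Then $\omega$ and $\omega'$ are independent.
\end{enumerate}
\end{theorem}

The proof distinguishes two kinds of behaviour on small scales.

\begin{definition}
A joining as in \ref{join:i} or \ref{join:ii} is \emph{transversal} if there are $Q_1,Q_2\in\mathcal Q$ and $c>0$ such that, for infinitely many $n$, both
\begin{equation}\label{eq:transversal}
\PP\big(f_{2^{-n}Q_1}(\omega')>f_{2^{-n}Q_1}(\omega)\big)\ge c\quad\text{and}\quad\PP\big(f_{2^{-n}Q_2}(\omega')>f_{2^{-n}Q_2}(\bar\omega)\big)\ge c.
\end{equation}
A joining as in \ref{join:i} is \emph{tangent} if $\PP(f_{2^{-n}Q}(\omega')\ne f_{2^{-n}Q}(\omega))\to0$ for every $Q\in\mathcal Q$.
\end{definition}

\subsection{Transversal joinings}

\begin{proposition}\label{prop:transversal}
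The components of a transversal joining are independent.
\end{proposition}
\begin{proof}
Let $F,G$ be cylinder functions bounded by $1$, with $\E F(\omega)=0$, and let $\eps>0$. We show that $|\E[F(\omega)G(\omega')]|\le4\eps$.

\emph{Step 1: reduction to an estimate on circuits.} Pass to lattice versions and run the dynamics from $\omega$ with independent clocks. By \ref{S3} there is $t$ with $\E[F(\omega)F(\omega_{2t})]\le\eps^2$. Reversibility and the Cauchy--Schwarz inequality give $|\E[F(\omega_t)G(\omega')]|\le\eps$. By \eqref{eq:avoid} there is a bounded $A\in\EE$, at distance $\delta>0$ from $\Gamma_F\cup\Gamma_G$, such that suppressing the updates outside $A$ changes $F(\omega_t)$ by at most $2\eps$ in $\LLL^2$. It remains to show that the updates inside $A$ change $\E[F(\cdot)G(\omega')]$ by at most $\eps$.

Cut $A$ into dyadic squares of small side $r$, and perform the updates one square after another. Let $\tilde\omega$ and $\tilde\omega_+$ be the configurations before and after the turn of $D$. Let $\omega''$ be $\omega'$ with fresh independent colours in $D$. The pairs $(\tilde\omega,\omega'')$ and $(\tilde\omega_+,\omega'')$ have the same law. So the contribution of $D$ equals
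\[
\E\big[(F(\tilde\omega_+)-F(\tilde\omega))\,(G(\omega')-G(\omega''))\big].
\]
Let $R_*$ be the square of side $\delta$ concentric with $D$. The first factor vanishes unless $\tilde\omega\in\Arm(4D,R_*)$ and the updates in $D$ change $\pi_{3D}$. The latter requires an update of a hexagon that has four arms to distance $r$, so it has probability at most $Ctr^{3/4}$. The second factor vanishes outside the event $N$ that $\omega'$ has no black circuit in $R_*$ surrounding $4D$. With $\QQ:=\PP(\,\cdot\mid\tilde\omega\in\Arm(4D,R_*))$, the contribution of $D$ is therefore at most $Ct\delta^{-5/4}r^2\,\QQ(N)$. So it suffices to prove that
\begin{equation}\label{eq:blocked}
\QQ(N)\to0\quad\text{as }r\to0,\text{ uniformly in }D.
\end{equation}

\emph{Step 2: junctions.} By \eqref{eq:transversal}, with probability at least $c$ the quad $2^{-n}Q_1$ is crossed by a black path of $\omega'$ and, in the other direction, by a white path of $\omega$. The same holds for $2^{-n}Q_2$ with a black path of $\omega$. Attach thin disjoint strips to the four boundary arcs of $Q_i$, slightly shortened. By \ref{S1} and the scale invariance of each component, we lose at most half of the probability by requiring the paths to reach the far sides of the strips. Cut these sides into short arcs and pass to a subsequence of the $n$. Then, with probability bounded below, the two paths land at four fixed ports of $Q_i$, scaled by $2^{-n}$.

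Call these two events \emph{junctions}. Each is an intersection of two crossing events. By translation invariance, their probabilities do not depend on where they are placed. By \eqref{eq:firstmoment}, for large $n$ the lower bound survives the replacement of $\omega$ by any of the configurations $\tilde\omega$.

\emph{Step 3: proof of \eqref{eq:blocked}.} Fix $\eps'>0$ and a large integer $K$. Choose scales $\rho_1<\dots<\rho_K$ at which junctions are available, with large consecutive ratios and with $\rho_K$ much smaller than $\delta$. Let $r$ be much smaller than $\rho_1$. Let $R_i$ be the square of side $\rho_i$ concentric with $D$, and let $N_i\supset N$ be the event that $\omega'$ has no black circuit in $R_i$ surrounding $4D$.

Suppose that $\QQ(N)\ge\eps'$, and let $i<K$. Apply Lemma~\ref{lem:extend} to $N_i$. Around $6R_i$, at distance of order $\rho_i$, place four disjoint junctions of scale $\rho_i$ and of alternating kinds. Glue the four landed arms of $\tilde\omega$ to the $\tilde\omega$-paths of the junctions, and glue these to four arms that continue to $\partial R_*$. Glue the four $\omega'$-paths to each other cyclically. All corridors can be chosen disjoint, because the arms and the circuit need to meet only inside the junctions.

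The resulting event is contained in $N_i\setminus N_{i+1}$ and in the conditioning event of $\QQ$. Its probability is at least a constant times $(r/\rho_i)^{5/4}(\rho_i/\delta)^{5/4}$. So $\QQ(N_i\setminus N_{i+1})\ge c'$, where $c'>0$ depends on $\eps'$ and on the junctions but not on $K$. These events are disjoint for different $i$, which is absurd if $K>1+1/c'$.
\end{proof}

\subsection{Tangent joinings}
For a joining of two copies of percolation, $S(D)$, $\sigma(D)$ and $\sigma^*(D)$ depend only on the generation $n$ of $D$. We write $S_n$, $\sigma_n$ and $\sigma_n^*$. Put
\[
e_n:=\sum_{D\in\DD_n,\ D\subset\Lambda}I_{\chi_\Lambda}(D).
\]
By subadditivity $e_n$ is nondecreasing. We call its limit $e\in[0,\infty]$ the \emph{rate} of the joining. By Proposition~\ref{prop:influence},
\begin{equation}\label{eq:rate}
c4^n\sigma_n\le e_n\le C4^n\sigma_n^*,\qquad\text{and hence}\qquad\sigma_n^*\le Ce4^{-n}.
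\end{equation}
For the independent joining, $e_n\ge c2^{3n/4}$.

\begin{proposition}\label{prop:finite}
A tangent joining has finite rate.
\end{proposition}
\begin{proof}
A cross at $D$ changes the left--right crossing of $8D$. Approximate the left--right crossing of $8\Lambda$ by a cylinder function whose quads avoid $\partial\Lambda$, and rescale. Tangency then gives $S_n\to0$. Call $n$ a \emph{record} if $S_j\le S_n$ for all $j\ge n$. There are infinitely many records, and at a record
\begin{equation}\label{eq:record}
\sigma^*_j\le2^{-5j/4}S_n,\qquad j\ge n.
\end{equation}

Fix a record $n$ and a square $R\in\DD_j$ with $j\le n$. Write $r:=2^{-n}$, $\rho:=2^{-j}$, $I:=I_{\chi_R}$ and $u_j:=(\rho/r)^{3/4}S_n$. By Proposition~\ref{prop:influence}\ref{inf:L1}, the squares $D\in\DD_n$ in $R$ satisfy $\sum_DI(D)\ge c_1u_j$. Let $D^\circ$ be $D$ without the squares of $\DD_{n+m}$ that touch $\partial D$. By Proposition~\ref{prop:influence}\ref{inf:U1} and \eqref{eq:record},
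\[
\sum_DI(D\setminus D^\circ)\le C2^m2^{-5m/4}u_j\le c_1u_j/4,
\]
once $m$ is a large enough absolute constant.

Substitute $\omega'$ on the sets $D^\circ$ one at a time, and let $Y$ be the number of steps at which $\chi_R$ changes. Then $\E Y=\sum_DI(D^\circ)\ge3c_1u_j/4$. To bound $\E[Y(Y-1)]$, refine each step into substitutions on squares of $\DD_{n+m+4}$. Two such squares from different sets $D^\circ$ are apart. Summing Proposition~\ref{prop:influence}\ref{inf:U2} over these pairs, with $d$ their distance, gives
\[
\E[Y(Y-1)]\le Cr^{5/2}S_n^2\,\rho^{-5/4}\sum d^{-5/4}\le Cr^{5/2}S_n^2\,\rho^{-5/2}(\rho/r)^4=Cu_j^2.
\]
Since $\PP(Y=1)\ge\E Y-\E[Y(Y-1)]$, we obtain $I(R)\ge c_1u_j/2-Cu_j^2$. On the other hand, $I(R)\le C\sup_{i\ge j}S_i$ by Proposition~\ref{prop:influence}\ref{inf:U1}. So there are absolute constants $u_*,C_*$ such that
\[
u_j\le u_*\quad\Longrightarrow\quad u_j\le C_*\sup_{i\ge j}S_i.
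\]
Choose $j_0$, independent of $n$, so that the last bound is at most $u_*/2$ for $j\ge j_0$. For a large record $n$ we have $u_n=S_n\le u_*$. As $u_{j-1}=2^{3/4}u_j$, downward induction gives $u_{j_0}\le u_*$. By \eqref{eq:record}, $4^n\sigma_n^*$ is therefore bounded along the records. So is $e_n$, by \eqref{eq:rate}, and $e_n$ is monotone.
\end{proof}

\subsection{The rate determines the joining}
We first show that, seen from far away, a substitution on a small square is described by a single number $\beta$.

\begin{lemma}\label{lem:onebit}
For each $\eps>0$ there is an odd integer $L$ with the following property. Consider lattice versions of a local coupling that includes $\omega$ and $\omega'$, and a dyadic square $D$ of side $r$. Let $F,G$ be cylinder functions bounded by $1$, with $\Gamma_F\cup\Gamma_G$ at distance at least $\delta\ge10Lr$ from $D$. Let $\hat\omega$ be a hybrid that equals $\omega$ on $LD$, and let $\hat\omega^D$ be the result of substituting $\omega'$ on $D$. Then
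\[
\Big|\E\big[G(\omega)\,(F(\hat\omega)-F(\hat\omega^D))\big]-\beta\,w\Big|\le\eps\,\delta^{-5/4}\sigma^*(D).
\]
Here $\beta\in[0,1]$ does not depend on $F,G,\hat\omega$. The number $w$ does not depend on which component is substituted on $D$, and $|w|\le C(r/\delta)^{5/4}$.
\end{lemma}
\begin{proof}
Let $K$ be a large integer, $R_i:=4K^iD$ for $i=0,\dots,3$, and $L:=8K^3+1$. Condition on all components outside $LD$ and on $\omega$ outside $R_3$. The difference $F(\hat\omega)-F(\hat\omega^D)$ vanishes outside the event $O$ that $\hat\omega$ has four alternating arms from $LD$ to distance $\delta/2$. This event is determined by the conditioning, and $\PP(O)\le C(Lr/\delta)^{5/4}$. Given the conditioning, $F(\hat\omega)$ and $G(\omega)$ are functions of $\pi_{R_3}(\omega)$.

Condition further on $\omega$ outside $R_0$. The difference vanishes unless both $\Arm(R_0,R_3)$ and $Z_D$ occur, and $Z_D$ is independent of everything conditioned on. Suppose that $\Arm(R_0,R_3)$ occurs and that $R_1\setminus R_0$ and $R_3\setminus R_2$ are simple. As a function of the colours in $R_0$, the bit of the outer annulus depends only on the bit of the inner one. Both bits are $1$ if $R_0$ is all black, and both are $0$ if it is all white. So they are the same function $h$. Thus
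\[
F=a_F+b_Fh,\qquad G=a_G+b_Gh,
\]
with coefficients determined outside $R_2$. Since $h(\omega)$ and $h(\omega^D)$ have the same conditional law, the conditional expectation of $G(\omega)(F(\hat\omega)-F(\hat\omega^D))$ equals $\phi\psi$, where
\[
\phi:=\PP\big(h(\omega)=1,\ h(\omega^D)=0\mid\omega\text{ outside }R_0\big),\qquad\psi:=b_Fb_G.
\]
Define $\phi$ through the inner bit whenever the inner annulus is simple, and $\psi$ through the outer bit whenever the outer annulus is simple. Set each equal to zero otherwise. Then $\phi$ is determined in $R_1$ and $0\le\phi\le\PP(Z_D)$, while $\psi$ is determined outside $R_2$ and $|\psi|\le4$.

Now average over $R_3\setminus R_0$, with $\QQ$ as in Lemma~\ref{lem:mixing}. Given $\eps'>0$, that lemma and \eqref{eq:simple} show that for large $K$ the average is
\[
\PP(\Arm(R_0,R_3))\,\big(\QQ[\phi]\,\QQ[\psi]+\theta\big),\qquad|\theta|\le\eps'\,\PP(Z_D).
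\]
Put $\beta:=\QQ[\phi]$ and $w:=\PP(\Arm(R_0,R_3))\,\E[\one_O\,\QQ[\psi]]$. We have $\PP(\Arm(R_0,R_3))\PP(O)\le C(r/\delta)^{5/4}$ with an absolute constant. Proposition~\ref{prop:influence}\ref{inf:Z} completes the proof.
\end{proof}

\begin{proposition}\label{prop:unique}
Two joinings with the same finite rate have the same law.
\end{proposition}
\begin{proof}
Realize them as $(\omega,\omega')$ and $(\omega,\omega'')$, with $\omega'$ and $\omega''$ conditionally independent given $\omega$. Conditional expectations given $\omega$ factorize over partitions, so the triple is a local coupling. Add an independent copy of $\omega$ as a fourth component, and pass to lattice versions.

Let $F,G$ be cylinder functions bounded by $1$, and let $A\in\EE$ be bounded and at distance $\delta>0$ from $\Gamma_F\cup\Gamma_G$. By \eqref{eq:avoid} it suffices to show that $\E[G(\omega)F(\cdot)]$ has the same value at the two hybrids obtained by substituting $\omega'$ or $\omega''$ on $A$. From now on, constants may depend on $A$, $\delta$ and the rate, but not on $\eps$. Fix a small $\eps$, take $L$ from Lemma~\ref{lem:onebit}, and let $r=2^{-n}\to0$.

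\emph{Step 1: replacement.} Order the squares $D\in\DD_n$ in $A$. Let $\hat\omega$ equal $\omega'$ on the squares before $D$, $\omega''$ on those after $D$, and $\omega$ elsewhere. Let $\tau_D'$ and $\tau_D''$ be the values of $\E[G(\omega)(F(\hat\omega)-F(\hat\omega^D))]$ when $\omega'$, respectively $\omega''$, is substituted on $D$. We must show that $\sum_D(\tau_D'-\tau_D'')=0$.

Resetting $\hat\omega$ to $\omega$ on $LD\setminus D$ changes $\tau'_D$ and $\tau_D''$ by $o(r^2)$, uniformly in $D$. To see this, first reset the squares of $\DD_{n+m}$ that touch $D$. By Proposition~\ref{prop:influence}\ref{inf:U1} and \eqref{eq:rate}, this costs $C2^{-m}r^2$. Then cut $D$ and the rest of $LD\setminus D$ into squares of $\DD_{n+m+5}$. The remaining change is a sum of mixed second differences, one for each pair consisting of a small square from each of the two sets. Such a difference vanishes unless each of the two squares matters in one of two hybrids. By Proposition~\ref{prop:influence}\ref{inf:U2}, the total is at most $C_{m,L}r^{4-5/4}$. As $m$ is arbitrary, the claim follows.

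Lemma~\ref{lem:onebit} and \eqref{eq:rate} now give
\begin{equation}\label{eq:tau}
|\tau_D'-\tau_D''|\le Cr^{5/4}|\beta_D'-\beta_D''|+C\eps r^2+o(r^2).
\end{equation}

\emph{Step 2: comparison of $\beta_D'$ and $\beta_D''$.} Apply Lemma~\ref{lem:onebit} with $\hat\omega=\omega$ and with both functions equal to $\chi_{\Lambda+z}$. The expectation in the lemma is then $\frac12I_{\chi_{\Lambda+z}}(D)$. Sum over the $r^{-2}$ points $z\in r\mathbb Z^2$ with $D\subset\Lambda+z$, and let $W$ be the sum of the corresponding numbers $w$. By translation invariance,
\[
|e_n'/2-\beta_D'W|\le C\eps,\qquad|e_n''/2-\beta_D''W|\le C\eps.
\]
The same computation for the independent component gives $W\ge(c-C\eps)r^{-3/4}$. Since $e_n'-e_n''\to0$, we conclude that $|\beta_D'-\beta_D''|\le C(\eps+o(1))r^{3/4}$.

Insert this in \eqref{eq:tau} and sum over the $O(r^{-2})$ squares. The result is $C\eps+o(1)$, and $\eps$ is arbitrary.
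\end{proof}

\subsection{Conclusion and consequences}

\begin{proof}[Proof of Theorem~\ref{thm:joinings}]
\ref{join:ii}. The map $M^{-1}$ sends a suitably rotated square to a rectangle that is not a square. By \ref{S1}, there is therefore $Q\in\mathcal Q$ with $\E f_Q(\omega')>\E f_Q(\omega)=\E f_Q(\bar\omega)$. By scale invariance \eqref{eq:transversal} holds with $Q_1=Q_2=Q$, and Proposition~\ref{prop:transversal} applies.

\ref{join:i}. A transversal joining corresponds to $t=\infty$, so assume that the joining is not transversal. Let $\Pi_n$ be the law of $(f_{2^{-n}Q}(\omega),f_{2^{-n}Q}(\omega'))_{Q\in\mathcal Q}$, a probability on a compact space. Two indicators with the same mean exceed each other with the same probability. So every limit point of $(\Pi_n)$ is the law of $(\omega,\omega)$ or of $(\omega,\bar\omega)$, as otherwise \eqref{eq:transversal} would hold. Moreover, $\Pi_{n+1}$ is the image of $\Pi_n$ under a continuous map that fixes these two laws. Hence $\Pi_n$ converges to one of them. After exchanging the colours of $\omega'$ if necessary, the joining is tangent. By Proposition~\ref{prop:finite} its rate is finite.

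Let $e(t)$ be the rate of $(\omega_0,\omega_t)$. On the lattice, the updates in $D\subset\Lambda$ during a time interval of length $u$ change $\chi_\Lambda$ with probability at most $Cur_D^2$. So $e(0)=0$, and $e(\cdot)$ is finite and Lipschitz. By \eqref{eq:avoid}, each $e_n$ is continuous in the law of the joining. Hence \ref{S3} gives $\liminf_{t\to\infty}e(t)\ge c2^{3n/4}$ for every $n$. Thus $e(\cdot)$ takes every finite nonnegative value, and Proposition~\ref{prop:unique} completes the proof.
\end{proof}

A \emph{subnoise} is a translation-invariant $\sigma$-field $y$ such that $y=\bigvee_i(y\wedge\FF_{A_i})$ for every finite partition of the plane into sets $A_i\in\EE$.

\begin{corollary}\label{cor:main}
\leavevmode
\begin{enumerate}[(i)]
\item\label{cor:sub} The only subnoises of the noise of percolation are the trivial and the full $\sigma$-field.
\item\label{cor:aut} Let $\Phi$ preserve the law of $\omega$, commute with translations, and satisfy $\Phi^{-1}\FF_U\subset\FF_U$ for all open $U$. Then $\Phi(\omega)=\omega$ a.s.\ or $\Phi(\omega)=\bar\omega$ a.s.
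\item\label{cor:iso} The noises $M_1\omega$ and $M_2\omega$ are isomorphic if and only if $M_1^{-1}M_2$ is a similarity.
\item\label{cor:lattice} For each mesh $\eta$ let two critical percolations be coupled in a way that is invariant under the translations of the lattice, with a range of dependence that tends to $0$ with $\eta$. Then every subsequential limit of the pair has the law of $(\omega_0,\omega_t)$ or of $(\omega_0,\bar\omega_t)$ for some $t\in[0,\infty]$.
\end{enumerate}
\end{corollary}
\begin{proof}
A joining defines the operator $Tg:=\E[g(\omega')\mid\omega]$. Let $P_t$ be the operator of $(\omega_0,\omega_t)$, and let $\Theta$ be that of $(\omega,\bar\omega)$. They commute, $\Theta^2=1$, and by \ref{S3} $(P_t)$ is a self-adjoint semigroup that converges to the expectation $P_\infty$. By Theorem~\ref{thm:joinings}, $T$ is $P_t$ or $P_t\Theta$, so $T^*T=P_{2t}$.

For \ref{cor:sub}, let $\omega'$ agree with $\omega$ on $y$ and be conditionally independent of $\omega$ given $y$. This is a joining, with $T=\E[\,\cdot\mid y]$. So $T=P_{2t}=P_{2kt}$ for all $k\ge1$, and $T$ is $P_0$ or $P_\infty$. For \ref{cor:aut}, the joining $(\omega,\Phi(\omega))$ has $T^*T=1$, which forces $t=0$. For \ref{cor:iso}, the two laws coincide if $M_1^{-1}M_2$ is a similarity. Otherwise apply $M_1^{-1}$ and Theorem~\ref{thm:joinings}\ref{join:ii}. For \ref{cor:lattice}, independence passes to the limit, and so does translation invariance, by \ref{S1}. So the limit is a joining.
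\end{proof}

\section{The extension to the completion}\label{sec:extension}

\subsection{Spectral sets and domains}
Let $\CCC$ be any noise Boolean algebra containing $\BBB$. For $y\in\CCC$ and $A\in\EE$ write $y_A:=y\wedge\FF_A$. The projections $\Delta_y:=1-\E[\,\cdot\mid y']$, $y\in\CCC$, commute. As in \cite[Section~7]{Ts14}, identify the von Neumann algebra that they generate with $\LLL^\infty(\mu)$ for a probability measure $\mu$, so that $\Delta_y$ becomes the indicator of a set $H_y$. Then $H_{y\vee z}=H_y\cup H_z$; all such relations are meant $\mu$-a.e. We abbreviate $H_{\FF_A}$ to $H_A$.

For $\psi\in\LLL^2$ and a measurable set $H$, let $\mu_\psi(H)$ be the squared norm of the projection of $\psi$ that corresponds to $H$. Note that $\mu(H^n)\to0$ if and only if $\mu_\psi(H^n)\to0$ for all $\psi$ in a total subset of $\LLL^2$.

The \emph{spectral set} $s$ consists of the points all of whose neighbourhoods $A\in\EE$ are such that $H_A$ occurs. It is a closed set, random under $\mu$. By \eqref{eq:avoid} it is a.e.\ bounded and avoids the dyadic lines. Compactness then gives
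\[
H_A=\{s\cap A\ne\emptyset\},\qquad A\in\EE.
\]
Up to equivalence, the law of $s$ does not depend on $\CCC$.

\begin{definition}
For a Borel set $E$ let $\FF_E:=\bigcap_{U\supset E}\FF_U$, the intersection being over open sets. Let $\overline\EE$ be the algebra of Borel sets $E$ such that $s\cap E$ and $s\setminus E$ are compact $\mu$-a.e.
\end{definition}

\begin{theorem}\label{thm:extension}
\leavevmode
\begin{enumerate}[(i)]
\item\label{ext:i} The map $E\mapsto\FF_E$ is a translation-covariant homomorphism of $\overline\EE$ into $\overline\BBB$ that extends the noise of percolation.
\item\label{ext:ii} Let $\CCC$ be any noise Boolean algebra containing $\BBB$. Every $x\in\CCC$ equals $\FF_E$ for some $E\in\overline\EE$.
\end{enumerate}
Hence the homomorphism is onto, and $\overline\BBB$ is the greatest noise Boolean algebra containing $\BBB$.
\end{theorem}

\begin{proof}[Proof of \ref{ext:i}]
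An open set $U$ is an increasing union of sets from $\EE$ with compact closures in $U$. So $\FF_U\in\Cl(\BBB)$, and $\E[\,\cdot\mid\FF_U]$ corresponds to $\{s\subset U\}$. Let $E$ be Borel. By Choquet's capacitability theorem for hitting probabilities \cite[Chapter~1]{Mo}, there are compact sets $K_1\subset K_2\subset\dots$ disjoint from $E$ such that $\{s\subset E\}=\bigcap_n\{s\cap K_n=\emptyset\}$ a.e. It follows that $\FF_E=\bigcap_n\FF_{K_n^c}\in\Cl(\BBB)$, and that
\begin{equation}\label{eq:FE}
\E[\,\cdot\mid\FF_E]\text{ corresponds to }\{s\subset E\}.
\end{equation}
In particular, the map extends the noise and preserves intersections, and $\FF_E$ is independent of $\FF_{E^c}$. Covariance is clear from the definition.

Now let $E\in\overline\EE$. For a.e.\ $s$ there is $A\in\EE$ with $s\cap A=s\cap E$. For fixed $A$, this event corresponds to $v:=\FF_{(A\cap E)\cup(A\cup E)^c}$. Members of $\BBB$, and hence their limits, split along $A$. So
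\[
v=(v\wedge\FF_A)\vee(v\wedge\FF_{A^c})\subset\FF_E\vee\FF_{E^c}.
\]
As $\EE$ is countable, $\FF_E\vee\FF_{E^c}$ is the full $\sigma$-field. So $\FF_E\in\overline\BBB$, with complement $\FF_{E^c}$.
\end{proof}

\subsection{Second moments}
Put $\chi:=\chi_\Lambda$. For $y\in\CCC$ and a dyadic square $D\subset\Lambda$, let $p_y(D):=\mu_\chi(H_{y_D})$.

\begin{lemma}\label{lem:quasi}
Let $y,z\in\CCC$, and let $D,D'\subset\Lambda$ be dyadic squares of side $r$ at distance $d\ge30r$. Then
\begin{gather}
p_y(D)\le Cr^{5/4},\qquad p_y(D)+p_{y'}(D)\ge cr^{5/4},\label{eq:onepoint}\\
\mu_\chi(H_{y_D}\cap H_{z_{D'}})\le Cd^{-5/4}p_y(D)p_z(D'),\label{eq:upper}\\
\mu_\chi(H_{y_D}\cap H_{z_{D'}})\ge c_Lr^{-5/4}p_y(D)p_z(D')\quad\text{if }d\le Lr.\label{eq:lower}
\end{gather}
The bounds \eqref{eq:onepoint} hold for every dyadic $D\subset\Lambda$.
\end{lemma}
\begin{proof}
Keep $y'$ and resample $y$. For every finite partition into sets $A_i\in\EE$, the $\sigma$-fields $y_{A_i}$ and $(y')_{A_i}$ are independent and generate everything. So we obtain a local coupling, whose hybrid $\omega^D$ results from resampling $y_D$. Thus $p_y(D)=\frac12I_\chi(D)$. Unlike a general influence, $p_y$ is monotone in $D$. Parts \ref{inf:U1} and \ref{inf:L1} of Proposition~\ref{prop:influence} therefore give
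\begin{equation}\label{eq:psigma}
p_y(D)\asymp\sigma^*(D).
\end{equation}
This proves the first bound in \eqref{eq:onepoint}. The second follows from $H_D=H_{y_D}\cup H_{(y')_D}$ and the case of the independent joining.

Next use the local coupling that resamples $y_D\vee z_{D'}$. The mixed second difference of $\chi$ over $D$ and $D'$ has mean square $4\mu_\chi(H_{y_D}\cap H_{z_{D'}})$, and likewise for subsquares of $D$ and $D'$. So \eqref{eq:upper} follows from Proposition~\ref{prop:influence}\ref{inf:U2} and \eqref{eq:psigma}. The bound \eqref{eq:lower} follows from part \ref{inf:L2} on taking the supremum over the subsquares.
\end{proof}

\begin{lemma}\label{lem:flow}
Let $y\in\CCC$ with $p_y(\Lambda)>0$, and let $n$ be a multiple of $11$. There is a probability vector $\nu$ on the squares $D\in\DD_n$ in $\Lambda$ with $p_y(D)>0$ such that
\[
X:=\sum_D\frac{\nu(D)}{p_y(D)}\one_{H_{y_D}}\qquad\text{satisfies}\qquad\int X^2\,d\mu_\chi\le\frac C{p_y(\Lambda)}.
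\]
\end{lemma}
\begin{proof}
Write $p:=p_y$, $L:=2^{11}$ and $n=11N$. Consider the tree whose level $k$ consists of the dyadic squares of side $L^{-k}$ in $\Lambda$. Put $\nu(\Lambda):=1$, and divide the mass of each square $D$ among its children $D_i$ in proportion to $p(D_i)$. This is possible because $P(D):=\sum_ip(D_i)\ge p(D)$. Summing over the squares of level $k$ with positive mass, define
\[
\Sigma_k:=\sum_D\frac{\nu(D)^2}{p(D)},\qquad V_k:=L^{5k/4}\sum_D\nu(D)^2.
\]
Then $\Sigma_0=1/p(\Lambda)$ and $\Sigma_{k+1}=\sum_D\nu(D)^2/P(D)$. Hence
\[
\Sigma_k-\Sigma_{k+1}\ge\sum_D\nu(D)^2\,\frac{P(D)-p(D)}{P(D)^2}.
\]
For any two distinct children, $P(D)-p(D)\ge\mu_\chi(H_{y_{D_i}}\cap H_{y_{D_j}})$. So \eqref{eq:lower} gives
\[
\Sigma_k-\Sigma_{k+1}\ge cL^{5k/4}\sum_D\ \sum_{D_i,D_j\text{ apart}}\nu(D_i)\nu(D_j).
\]
Each child fails to be apart from fewer than $3600$ children, and $3600L^{-5/4}<\frac12$. Therefore
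\[
V_k\le C(\Sigma_k-\Sigma_{k+1})+\tfrac12V_{k+1},\qquad k<N.
\]
Also $V_N\le C\Sigma_N\le C\Sigma_0$ by \eqref{eq:onepoint}. Summing, we find $\sum_{k\le N}V_k\le C\Sigma_0$.

Now expand $X^2$. By the Cauchy--Schwarz inequality, the pairs that are not apart contribute at most $C\Sigma_N$. By \eqref{eq:upper}, the other pairs contribute at most $C\sum\nu(D)\nu(D')d^{-5/4}$. The pairs with $d\le L^{-k}$ have total mass at most $9L^{-5k/4}V_k$, so the last sum is at most $C\sum_{k\le N}V_k$.
\end{proof}

\subsection{Finding the domain}

\begin{proof}[Proof of Theorem~\ref{thm:extension}\ref{ext:ii}]
Let $n\to\infty$ through multiples of $11$, and put $r:=2^{-n}$. To each $D\in\DD_n$ in $\Lambda$ attach a square $D^*\in\DD_n$ in $\Lambda$ at distance exactly $30r$.

\emph{Step 1: $x$ and $x'$ are rarely active side by side.} Let
\[
N_n:=\bigcup_D\Big[\big(H_{x_D}\cap H_{(x')_{D^*}}\big)\cup\big(H_{(x')_D}\cap H_{x_{D^*}}\big)\Big].
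\]
We claim that $\mu(N_n)\to0$. The products $\psi=\E[F\mid x]\,\E[G\mid x']$, with $F,G$ cylinder functions, are total in $\LLL^2$. Fix one of them and $\eps>0$. By \eqref{eq:avoid} there is $A\in\EE$, at positive distance from $\Gamma_F\cup\Gamma_G$, with $\mu_\psi(H_{A^c})\le\eps$. This bounds the joint contribution of all $D\subset A^c$. For $D\subset A$ and large $n$, the independence of $x$ and $x'$ and Proposition~\ref{prop:influence}\ref{inf:U1} give
\[
\mu_\psi\big(H_{x_D}\cap H_{(x')_{D^*}}\big)=\|\Delta_{x_D}\E[F\mid x]\|^2\,\|\Delta_{(x')_{D^*}}\E[G\mid x']\|^2\le\mu_F(H_D)\,\mu_G(H_{D^*})\le C_{A,F,G}\,r^{5/2}.
\]
The same holds with $D$ and $D^*$ exchanged. There are $r^{-2}$ squares, so $\limsup\mu_\psi(N_n)\le\eps$. This proves the claim.

\emph{Step 2: approximation by elementary sets.} Let $A_n$ be the union of the squares $D$ with $p_x(D^*)\ge p_{x'}(D^*)$. For these squares $p_x(D^*)\ge cr^{5/4}$, by \eqref{eq:onepoint}. Let $y:=(x')_{A_n}$, and suppose that $p_y(\Lambda)>0$. Take $\nu$ and $X$ from Lemma~\ref{lem:flow}, and put
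\[
X':=\sum_D\frac{\nu(D)}{p_y(D)}\one_{H_{y_D}\cap H_{x_{D^*}}}.
\]
Then $X'\le X$, and $X'$ vanishes outside $N_n$. By \eqref{eq:lower}, $\int X'\,d\mu_\chi\ge c$. The Cauchy--Schwarz inequality gives $p_y(\Lambda)\le C\mu_\chi(N_n)$. The same argument applies to $x_{\Lambda\setminus A_n}$. Thus the $\sigma$-fields
\[
z^n:=(x')_{A_n}\vee x_{\Lambda\setminus A_n}
\]
satisfy $p_{z^n}(\Lambda)\to0$.

We now pass from $\chi$ to an arbitrary cylinder function $F$. Given $\eps$, choose $A\in\EE$ at positive distance from $\Gamma_F$ with $\mu_F(H_{A^c})\le\eps$. Cut $A\cap\Lambda$ into finitely many small dyadic squares. Proposition~\ref{prop:influence}\ref{inf:U1} and \eqref{eq:psigma} give
\[
\mu_F(H_{z^n})\le\eps+C_{A,F}\,p_{z^n}(\Lambda).
\]
Hence $\mu(H_{z^n})\to0$.

\emph{Step 3: the limit set.} Pass to a subsequence along which $\sum_n\mu(H_{z^n})<\infty$, and let $E_\Lambda:=\liminf A_n$. In the Boolean algebra $\CCC$, the element $z^n$ is the symmetric difference of $x_\Lambda$ and $\FF_{A_n}$. So $H_{A_n\triangle A_m}\subset H_{z^n}\cup H_{z^m}$, and the sets $H_{(x')_\Lambda}$ and $H_{\Lambda\setminus A_n}$ agree outside $H_{z^n}$. By the Borel--Cantelli lemma, a.e.\ $s$ satisfies $s\cap A_n=s\cap E_\Lambda$ for all large $n$. Thus $E_\Lambda\in\overline\EE$ and
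\[
H_{(x')_\Lambda}=\{s\cap(\Lambda\setminus E_\Lambda)\ne\emptyset\}.
\]
Repeat this in every square of $\DD_0$, and let $E$ be the union of the resulting sets. Since $s$ is bounded, $E\in\overline\EE$ and $H_{x'}=\{s\not\subset E\}$. By \eqref{eq:FE}, $x=\FF_E$.
\end{proof}

\begin{remark}
A covering argument with Proposition~\ref{prop:influence}\ref{inf:U1} shows that $s$ a.e.\ avoids any given set of zero $\frac54$-dimensional Hausdorff measure. So $\overline\EE$ contains every Borel set with such a boundary, and in particular every piecewise smooth domain. The various algebras of domains discussed in \cite[Section~1.6]{Ts14} are therefore all subalgebras of $\overline\EE$.
\end{remark}

\appendix
\section{Proofs of the lemmas on arms}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:landing}]
Assume that $r_R=1$. Let $0<\delta\ll\rho\ll1$, and let $R^+$ be $5R$ enlarged by $\delta$ on each side. Consider the event that no point of $\partial(5R)$ has three disjoint monochromatic arms
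\begin{enumerate}[(a)]
\item\label{bad:a} inside $5R$, from distance $2\rho$ to distance $1/4$, or
\item\label{bad:b} inside $R^+$, from distance $2\delta$ to distance $\rho/10$.
\end{enumerate}
A square lies in a half-plane at each of its boundary points. So the event fails with probability at most $C\rho+C\delta/\rho^2$, which we make smaller than $\eps$. Suppose that it occurs, and take four alternating arms.

The cluster of an arm in the annulus meets $\partial(5R)$ only between the ends of the two neighbouring arms. Move the end of the arm to the last such point in the counterclockwise direction. An interface starts there and runs along the cluster. If it returned to $\partial(5R)$ before reaching $4R$, it would do so at an earlier point of the cluster, and it would cut the cluster off from $4R$. So it crosses the annulus. Two such interfaces are flanked by three disjoint arms. By \ref{bad:a}, the four new ends are therefore at distance at least $\rho$ from each other.

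Let $a$ be one of these ends. Its cluster within distance $\rho/10$ of $a$ reaches $\partial R^+$. Otherwise a path of the opposite colour in $R^+$ would separate that cluster from $\partial R^+$. This path would pass within distance $\delta$ of $a$, and its two halves together with the arm would contradict \ref{bad:b}.

Finally, cover $\partial R^+$ by finitely many squares $q$ of side $\delta/10$, and let $U$ be the square of side $\rho/2$ concentric with $q$. The prolonged arms land at four of these ports, and the four ports are at positive distance from each other.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:extend}]
Put $a:=(r_{R_0}/r_R)^{5/4}$. The event $N\cap\Arm(R_0,5R)$ is independent of $\Arm(6R,R_3)$. By \eqref{eq:arm}, its probability is therefore at least $c\eps a$. Apply Lemma~\ref{lem:landing} with a parameter $\eps'$. The exceptional event is independent of $\Arm(R_0,2R)$, so it removes probability at most $C\eps'a$. Take $\eps':=c\eps/(2C)$, and choose the most likely system of ports.
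\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:mixing}]
Let $M,J$ be large, $K>M^J$, and $T_i:=M^iR_1$. Let $\psi_i$ be the conditional expectation of $\psi$ under $\QQ$, given the colours in $T_i$. This is a martingale bounded by $1$. So $\QQ[(\psi_{i+1}-\psi_i)^2]\le1/J$ for some $i<J$.

Let $\psi'$ be the expectation of $\psi$ given the event $\Arm(20T_i,R_3)$ and the colours in the annulus $T_{i+1}\setminus20T_i$. Suppose that this annulus is simple and that $\Arm(R_0,T_{i+1})$ occurs. Then each of its four crossing clusters is connected to $R_0$. So $\Arm(R_0,R_3)$ is equivalent to $\Arm(20T_i,R_3)$, and $\psi_{i+1}=\psi'$. By \eqref{eq:simple},
\begin{equation}\label{eq:close}
\QQ(|\psi_i-\psi'|\ge\eps)\le\frac1{J\eps^2}+CM^{-3/4}.
\end{equation}

Let $\nu$ be $\PP$ conditioned on four alternating arms that cross $R_3\setminus20T_i$ and land at fixed inner ports. Let $N$ be determined in $T_i$ with $\QQ(N)\ge\eps$, and let $N'$ be determined in $R_3\setminus20T_i$. Lemma~\ref{lem:extend} and gluing give
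\[
\QQ(N\cap N')\ge c_\eps\,\nu(N'),
\]
where $c_\eps$ does not depend on $M$ or $J$. Choose $M$ and $J$ so that the right-hand side of \eqref{eq:close} is smaller than $c_\eps/2$. Let $a$ be a median of $\psi'$ under $\nu$. Taking $N=\{\psi_i\ge a+\eps\}$ and $N'=\{\psi'\le a\}$, we see that $\QQ(\psi_i\ge a+\eps)<\eps$. Symmetrically, $\QQ(\psi_i\le a-\eps)<\eps$. The covariance of $\phi$ and $\psi$ equals that of $\phi$ and $\psi_i$, which is therefore at most $C\eps$ in absolute value. Replacing $\eps$ by $\eps/C$ completes the proof.
\end{proof}

\end{document}
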